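\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Two-Dimensional Complexes and Hyperbolic Reflection Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge3$. A finite two-dimensional complex is PL homeomorphic to the nerve of a convex cocompact right-angled reflection group of hyperbolic $(d+1)$-space exactly when it has a PL embedding in the $d$-sphere. In particular every such complex occurs in dimension six. For each $p\ge2$ the Pontryagin surface $\Pi_p$ is the limit set of such a group in dimension five, the least possible. This was known for $p\le 8$.
\end{abstract}

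\maketitle

\section{Results}

Dranishnikov showed in \cite{Dr} that every finite two-dimensional complex has a subdivision which is the nerve of a word hyperbolic right-angled Coxeter group. In this note we find the smallest hyperbolic space in which such a group can be chosen to act as a convex cocompact reflection group. The answer depends only on the embedding dimension of the complex. As a consequence we settle, for all Pontryagin surfaces, the problem of finding the least dimension in which a given compactum is a convex cocompact limit set. For the general problem see \cite{Ka2} and the introduction of \cite{MZ}.

A \emph{right-angled reflection group} of $\Hy^n$ is the group generated by the reflections in the facets of a finite-sided polyhedron whose dihedral angles are all $\pi/2$. The volume may be infinite. The \emph{nerve} has a vertex for each facet and a simplex for each set of pairwise adjacent facets. The group is \emph{convex cocompact} if it acts cocompactly on the convex hull of its limit set. It is then word hyperbolic, and the limit set is its Gromov boundary.

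\begin{theorem}\label{main}
Let $d\ge3$ and let $X$ be a finite simplicial complex of dimension at most two. There is a convex cocompact right-angled reflection group of $\Hy^{d+1}$ whose nerve is PL homeomorphic to $X$ if and only if $X$ has a PL embedding in $S^d$. In particular there is always such a group in $\Hy^6$.
\end{theorem}

Let $X_p$ be the complex obtained by attaching a disc to a circle by a covering map of degree $p$. As in \cite{Dr}, \cite{DLMR} and \cite{MYZ}, the boundary of a word hyperbolic right-angled Coxeter group whose nerve triangulates $X_p$ is called a \emph{Pontryagin surface} $\Pi_p$.

\begin{corollary}\label{pont}
For every $p\ge2$ there is a convex cocompact right-angled reflection group of $\Hy^5$ whose nerve triangulates $X_p$. Its limit set is a Pontryagin surface $\Pi_p$, and does not embed in $S^3$.
\end{corollary}

The closest earlier result is that of Ma, Yoon and Zheng \cite{MYZ}, who prove Corollary~\ref{pont} for $2\le p\le8$. The cases $p=2,3$ had been treated by Ma and Zheng. Douba, Lee, Marquis and Ruffoni \cite{DLMR} realize a subdivision of any finite complex of dimension at most three, in a hyperbolic space whose dimension grows with the complex. They had earlier found the orientable Pontryagin sphere in the boundary of $\Hy^4$, and Bourdon \cite{Bo} had found Menger curve limit sets. The idea of obtaining a reflection group by covering a two-dimensional complex in $\R^4$ with round balls appears in work of Kapovich \cite{Ka1}, who treats subcomplexes of a cubical lattice and allows angles other than $\pi/2$.

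The table gives, for several complexes, the least $n$ for which a triangulation of the complex is the nerve of a convex cocompact right-angled reflection group of $\Hy^n$. We make no claim about prescribed triangulations; ours are very fine.

\begin{center}
\begin{tabular}{lc}
Complex & Least $n$\\ \hline
closed orientable surface of positive genus & 4\\
closed nonorientable surface & 5\\
$X_p$, for any $p\ge2$ & 5\\
$2$-skeleton of the $6$-simplex & 6\\ \hline
\end{tabular}
\end{center}

\section{About the proof}

One direction of Theorem~\ref{main} is easy. In the Klein model a right-angled polyhedron $P\subset\Hy^{d+1}$ is the intersection of the open ball with a compact convex polytope. The proper faces of $P$ correspond to the simplices of the nerve \cite{Vi}. So the barycentric subdivision of the nerve is a subcomplex of the barycentric subdivision of the boundary of the polytope, which is a PL $d$-sphere.

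For the other direction we work at infinity. A \emph{pattern} is a finite family of closed round balls in $\R^d$, any two of which are orthogonal or disjoint. Its nerve has a simplex for each set of pairwise orthogonal balls. In the upper half-space, the region $P$ above the hemispheres over these balls is a right-angled polyhedron with the same nerve, and is a fundamental domain for its reflection group \cite{Vi}.

This group is convex cocompact. Indeed, let $\xi$ be an ideal point of the closure $\overline P$. The spheres through $\xi$ are pairwise orthogonal, so their reflections generate a finite group. The translates of $\overline P$ by this group cover a neighborhood of $\xi$, so $\xi$ is not a limit point. Hence $P$ meets the convex hull of the limit set in a compact set. It therefore suffices, given $X\subset\R^d$, to find a pattern whose nerve is PL homeomorphic to $X$.

We represent the ball with center $c$ and radius $r$ by the function
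\[
v(x)=\frac{r^2-|x-c|^2}{2r}.
\]
The span of $1,x_1,\dots,x_d,|x|^2$ carries a form of signature $(d+1,1)$ for which
\[
\langle v,v'\rangle=\frac{r^2+r'^2-|c-c'|^2}{2rr'}.
\]
Balls and half-spaces are thus unit vectors, and orthogonality has its usual meaning. We identify a disc in $\R^2\subset\R^d$ with the ball of the same center and radius. The discs span a subspace $\R^{3,1}$, and the unit vector $e=x_3$ is orthogonal to it.

Our pattern is glued from slightly deformed copies of one square tile. For a point $y$ of the unit square $Q$, put $m(y)=1$ if $y$ is a corner. Let $m(y)$ be the distance to the nearest corner if $y$ is any other point of $\partial Q$, and the distance to $\partial Q$ if $y$ is interior.

\begin{proposition}\label{tile}
For every $\eta>0$ there is a pattern of discs, invariant under the symmetries of $Q$, whose nerve is a rectilinear triangulation $T$ of $Q$ with vertices at the centers. The boundary $\partial Q$ is a full subcomplex, each side contains vertices other than its ends, and the following hold.
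\begin{enumerate}
\item[(a)] The disc centered at $y$ has radius less than $\eta\,m(y)$.
\item[(b)] For each $\varepsilon>0$ there is $\varepsilon'>0$ with this property. If the balls at the vertices of $\partial Q$ are moved in $\R^d$ by less than $\varepsilon'$, consecutive ones remaining orthogonal, then the others can be moved by less than $\varepsilon$ so that all adjacent balls are orthogonal.
\end{enumerate}
\end{proposition}

Moving a ball means changing its center and radius. Property (a) lets many tiles meet along an edge or at a vertex without colliding. Property (b) lets us use squares that are only approximately square. We prove the proposition in Section~3. In Section~4 we use the corrugations of Nash and Kuiper to cut $X$ into approximate squares, and glue the tiles.

\begin{proof}[Proof of Corollary~\ref{pont}, given Theorem~\ref{main}]
On the boundary of a solid torus in $\R^3$ take a simple closed curve that meets each meridian disc in $p$ points, and join it to the core along radii of these discs. In PL form this embeds the mapping cylinder of the $p$-fold covering of a circle. Coning the curve from a point of $\R^4-\R^3$ embeds $X_p$. So the theorem gives a group $W$ acting on $\Hy^5$.

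Let $\Lambda$ be its limit set and $\mathbf F$ a field. By \cite{BM} we have $\check H^2(\Lambda;\mathbf F)\cong H^3(W;\mathbf FW)$. By \cite[\S8.5]{Da} this is a direct sum of groups $H^2(L';\mathbf F)$, where the $L'$ are subcomplexes of the nerve and include the nerve itself. Each of these groups is a quotient of $H^2(X_p;\mathbf F)$. So $\check H^2(\Lambda;\mathbf F)\ne0$ exactly when the characteristic of $\mathbf F$ divides $p$. For a compact subset of $S^3$, Alexander duality makes the vanishing of $\check H^2$ independent of the field.
\end{proof}

\section{The tile}

In this section $k$ is a large integer, and $c,C$ denote positive absolute constants.

\subsection*{The triangulation}
Let $O$ be a regular octagon of side $k^3$. Cut it into eight triangles from its center, and subdivide each in the standard way into $k^6$ congruent triangles. The edges have length less than $2$, those on $\partial O$ have length $1$, and a disc of radius $t\ge1$ contains at most $Ct^2$ vertices. We call the vertices of $O$ \emph{inner} vertices. Distances between them are measured in this octagon, which serves only as a combinatorial model.

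Divide $\partial O$ into closed segments called \emph{blocks}. On each of four alternate sides, the middle segment of length $k^2$ is a \emph{long} block. All other blocks have length $k$. The number $b$ of blocks is at most $8k^2$. Since the angles of $O$ are obtuse, nonconsecutive blocks are at distance at least $k$.

For each block add a new vertex and cone the block from it. For each two consecutive blocks add the triangle spanned by their common endpoint and their two new vertices. The result is a triangulated disc $T$, whose boundary is the cycle of new vertices and is a full subcomplex. We call the new vertices \emph{outer}. The four that belong to long blocks are \emph{corner} vertices and the others are \emph{side} vertices. So $T$ is a combinatorial square, with the full symmetry of a square. Repeated reflection in its sides gives a periodic triangulation $\widetilde T$ of the plane.

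Every $3$-cycle of $\widetilde T$ bounds a triangle, and every $4$-cycle has a diagonal. For cycles within a copy of $O$ this holds because all interior degrees are at least six. There are no such short cycles of outer vertices. The remaining cycles are covered by three observations.
\begin{itemize}
\item Two outer vertices with a common inner neighbor span a triangle with it.
\item Two nonadjacent vertices of a block have no common inner neighbor outside that block.
\item If two adjacent inner vertices lie in the union of two consecutive blocks, then the edge between them lies in one of these blocks.
\end{itemize}

\subsection*{The discs}
We use the right-angled case of Thurston's circle pattern theorem \cite[\S13.7]{Th}, \cite{CL}. Suppose that in the universal cover of a triangulated torus every $3$-cycle bounds a triangle and every $4$-cycle has a diagonal. Then there are radii $r_i>0$, unique up to a common factor, such that the Euclidean triangles with edge lengths $(r_i^2+r_j^2)^{1/2}$ have angle sum $2\pi$ at every vertex.

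Apply this to the quotient of $\widetilde T$ made of four copies of $T$. Then $\widetilde T$ becomes a rectilinear triangulation of the plane. By uniqueness the radii respect all the symmetries, so after scaling $T$ triangulates $Q$. Put a disc of radius $r_i$ at each vertex. Adjacent discs are orthogonal.

Each triangle is congruent to the one in $\R^3$ with vertices $c_1=(r_1,0,0)$, $c_2=(0,r_2,0)$, $c_3=(0,0,r_3)$. At its point $q=\sum\lambda_ic_i$ we have
\[
|q-c_i|^2-r_i^2=|q|^2-2\lambda_ir_i^2 .
\]
This is positive if $\lambda_i=0$, and its average with weights $\lambda_i$ is $-|q|^2<0$. So each closed disc lies in the open star of its center, and each triangle is covered by its three open discs. In particular nonadjacent discs are disjoint, and we have a pattern with nerve $T$. Moreover, no point lies in more than three discs, no disc contains the center of another, and a disc meets the line of a side of $Q$ only if it is centered on that line.

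\subsection*{Proof of (a)}
We use a form of the length--area lemma of Rodin and Sullivan \cite{RS}. Given a path in $T$ that avoids the corner vertices, replace each side vertex by the vertices of its block. This gives a connected set of inner vertices, which we call the \emph{trace} of the path.

\begin{lemma}\label{area}
Let $x\in O$ and $a\in\{1,k,k^2\}$. Consider a plane band of width $w$, swept out by parallel segments or concentric quarter circles of length at most $\ell$, where $\ell\ge w$. Let $\mathcal D$ be a family of discs that covers no point more than twelve times. Suppose that each disc is labelled by an inner or side vertex, by an inner vertex if $a=1$, and that no label is used more than four times.

Suppose that for each curve of the band, the labels of the discs that meet it include a path whose trace runs from within distance $a$ of $x$ to distance at least $ak/3$ from $x$. Then $w\le C\ell/\log k$.
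\end{lemma}

\begin{proof}
Give an inner vertex $y$ the weight $1/(a+|y-x|)$ if $|y-x|\le ak/3$, and weight $0$ otherwise. The squares of these weights sum to at most $C\log k$. If $a\ge k$, give each side vertex the total weight of its block. The $j$th nearest block to $x$ has $a+\dist\ge cjk$, so its side vertex has weight at most $C/j$. Hence the weights $\mu_D$ of the labels satisfy $\sum\mu_D^2\le C\log k$.

A trace as in the statement meets each annulus of width $2$ about $x$ between the radii $a$ and $ak/3$. So its weight is at least $c\log k$. Integrating across the band gives
\[
cw\log k\le\sum\mu_D\min(2r_D,w),
\]
where the sum is over the discs that meet the band and $r_D$ is the radius of $D$. Each of these discs contains a disc of radius $\min(r_D,w)$ lying within $2w$ of the band. Comparing areas gives $\sum\min(2r_D,w)^2\le Cw\ell$. The Cauchy--Schwarz inequality finishes the proof.
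\end{proof}

\emph{Corner discs.} Let $\rho<1/2$ be their radius. Take the segments in $Q$ parallel to a side, at distances $t\in(0,\rho)$ from it, that run between the two corner discs of that side. They miss the open corner discs. The open discs covering such a segment give a path whose trace joins two long blocks, and these are at distance at least $k^3$. Take $x$ in one of the two blocks and $a=k^2$. The lemma gives $\rho\le C/\log k$.

\emph{Side discs.} Let such a disc have radius $r$, and let its center be at distance $R$ from a nearest corner $o$. Then $r<R$ and $\rho<R$. By symmetry the disc is not adjacent to the corner at the other end of its side, so $R+r<1-\rho$. Hence the quarter circles in $Q$ about $o$, with radii in $(R,R+r)$, miss all the corner discs. Each runs from our disc to a side disc on another side of $Q$. The blocks of these two discs are separated along $\partial O$ by long blocks, so their distance is at least $k^2$. The lemma with $a=k$ gives $r\le CR/\log k$.

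\emph{Inner discs.} Let the disc $D$ of the inner vertex $x$ have radius $r$. Let its center be at distance $R>r$ from the line $L$ of a nearest side of $Q$. At most two blocks come within $k/3$ of $x$, and if there are two then they are consecutive. Call their discs \emph{near}. Inversions in the near discs generate a group $G$ of order at most four. Let $\pi$ be the map that folds the plane, by elements of $G$, onto the complement of the open near discs. Each near disc is centered on $L$ or disjoint from it, so $\pi$ maps $L$ into $L\cup\{\infty\}$. Also $\pi(D)\subset D$.

Take the perpendiculars to $L$ from the diameter of $D$ parallel to $L$. Let $Q'$ be $Q$ minus the open outer discs. It is a compact subset of the interior of $Q$, covered by the open inner discs. The image of a perpendicular under $\pi$ starts in $D\cap Q'$ and ends outside $Q'$. It first leaves $Q'$ through an outer disc that is not near. So the inner discs that it meets include a path from $x$ to a vertex at distance at least $k/3$ from $x$.

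Let $\mathcal D$ consist of the images of the inner discs under $G$, with their original labels. These are bounded discs, because the orbit of $\infty$ lies on the line of a side of $Q$. The lemma with $a=1$ gives $r\le CR/\log k$.

So (a) holds when $k$ is large.

\subsection*{Proof of (b)}
Write $v_i\in\R^{3,1}$ for the discs, and let $n$ be the number of inner vertices. Hold the outer discs fixed and let the inner ones vary in the plane. There are $3n$ unknowns. There is one equation $\langle v_i,v_j\rangle=0$ for each edge not in $\partial T$, and by Euler's formula there are $3n+b-3$ of these. We will drop $b-3$ equations, and then recover them by using the third dimension.

The linearized system has trivial kernel. Indeed, the angle $\theta$ at $i$ in a triangle $ijl$ satisfies
\[
\cos\theta=\bigl(1+r_j^2/r_i^2\bigr)^{-1/2}\bigl(1+r_l^2/r_i^2\bigr)^{-1/2},
\]
so it has positive derivatives with respect to $\log(r_j/r_i)$ and $\log(r_l/r_i)$. The angle sum at an inner vertex stays equal to $2\pi$. So the variation of $\log r_i$ is an average, with positive weights, of its values at the neighbors of $i$. As in \cite{Th}, the maximum principle shows that it vanishes. All triangles are then rigid to first order, and the centers do not move.

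Call a function $\omega$ on the edges not in $\partial T$ a \emph{stress} if it annihilates the image of the linearized system. The stresses form a space of dimension $b-3$. At an inner vertex $i$, the vector $\sum_j\omega_{ij}v_j$ is both proportional and orthogonal to $v_i$, so it is zero.

Any three of the functions $v_j$ are linearly independent. They are all negative near infinity, so a relation would express one of them as a nonnegative combination of the other two. But each is positive at its own center, where the others are negative. Hence an inner vertex that meets the support of a stress meets at least four edges of the support.

\begin{lemma}\label{support}
The support of a nonzero stress meets at least $k^3/2$ inner vertices.
\end{lemma}

\begin{proof}
Let $U$ be a connected component of the set of inner vertices that meet the support. Each vertex of $U$ has at least four neighbors that are outer or in $U$. The inner vertices lie on concentric octagonal rings, numbered from $0$ to $k^3$. A vertex other than the center has two neighbors in its ring. It has two more inwards and at most two outwards, unless it is a corner of its ring, when it has one inwards and at most three outwards.

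Suppose that $U$ misses the last ring, and consider the outermost ring that it meets. This cannot be ring $0$. Each vertex of $U$ in it has both its ring neighbors in $U$, so $U$ contains the whole ring. A corner of the ring then has at most three neighbors in $U$, a contradiction.

So $U$ meets the last ring. If $|U|<k^3/2$, then the innermost ring that it meets has sides longer than $|U|$. A maximal run of vertices of $U$ in this ring therefore contains at most one corner. Either the run is a single vertex, or one of its ends is not a corner. In both cases that vertex has at most three neighbors that are outer or in $U$, again a contradiction.
\end{proof}

Call two edges of $O$ \emph{separated} if no end of one is equal or adjacent to an end of the other. An inner vertex has at most two outer neighbors. So by Lemma~\ref{support} a nonzero stress is nonzero on at least $ck^3$ edges of $O$. Given any $b$ edges of $O$, all but $Cb\le Ck^2$ edges of $O$ are separated from each of them. For large $k$ we can therefore choose, one at a time, $b-3$ pairwise separated edges of $O$, each of which lowers by one the dimension of the space of stresses vanishing on those chosen so far. Let $S$ be the set of these edges. When the equations for $S$ are dropped, the linearized system becomes invertible.

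Now move the outer vectors $v_s$ to nearby unit vectors $v'_s\in\R^{d+1,1}$. We look for inner vectors of the form $u_i+z_ie$. Here $u_i\in\R^{3,1}$ is a unit vector, $|z_i|\le t$ for a small fixed $t$, and $z_i=0$ unless $i$ is an end of an edge of $S$. By separation, $z_iz_j=0$ on every edge of $O$ outside $S$. The implicit function theorem gives a continuous solution $u=u(v',z)$ of all the orthogonality equations outside $S$. When the outer vectors are not moved, this solution is $u_i=v_i$ for every $z$.

For $ij\in S$ put $h_{ij}=\langle u_i,u_j\rangle$. It tends to $0$ as $v'\to v$, uniformly in $z$. The remaining equations are $z_iz_j=-h_{ij}$. Order the ends of each edge of $S$. The rule
\[
(z_i,z_j)\longmapsto\Bigl(\sqrt{|h_{ij}|},\ -\operatorname{sign}(h_{ij})\sqrt{|h_{ij}|}\Bigr),\qquad ij\in S,
\]
is continuous, and maps the cube $[-t,t]^{2|S|}$ into itself when $v'$ is close to $v$. By Brouwer's theorem it has a fixed point, and this solves the remaining equations. Finally rescale the vectors to unit length. Since $t$ may be as small as we please, this proves (b), and with it Proposition~\ref{tile}.

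\section{Gluing the tiles}

Let $X$ have a PL embedding in $S^d$. After subdivision we may regard it as a linear simplicial complex in $\R^d$.

\subsection*{Cutting into squares}
About each vertex $q$ of $X$ take a small closed ball $B_q$. Choose these balls disjoint, each meeting only the simplices that contain its center. Removing their interiors turns each triangle into a right-angled hexagon, with three straight sides and three circular ones.

Cut each hexagon into six quadrilaterals by smooth spokes from an interior point to the midpoints of the sides. Take the spokes straight near their ends, perpendicular to the sides, and at angles $\pi/3$ at the center. Near the center, replace the hexagon by the graph of $\psi h$ in a normal direction. Here $\psi$ is a bump function of small support, equal to $1$ near the center. The function $h$ is linear on each of the six sectors, and has slope alternately $\pm1/\sqrt2$ along the spokes. Consecutive spokes are now perpendicular, so every quadrilateral has four right angles.

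Let $Y$ be the complex of unit squares and unit edges with this combinatorics, including the truncated edges of $X$ that lie in no triangle. Write $d_Y$ for its path metric. We parametrize the truncated complex by an embedding $F_0\colon Y\to\R^d$ that is a smooth embedding on each closed cell, as follows.

Near the vertices of $Y$ use isometries, or logarithmic polar coordinates at the vertices on the spheres $\partial B_q$. These are conformal, and we normalize them to have unit speed at the vertex. Extend the parametrization along the edges. Then extend it to a collar in each square, with normal derivative perpendicular to the edge and of the same length as the tangential derivative. Finally extend it over the squares. Thus $dF_0$ is conformal along the boundary of every square.

Let $Y_q=F_0^{-1}(\partial B_q)$, a subcomplex of the $1$-skeleton. Attaching a cone to each $Y_q$ recovers $X$ up to PL homeomorphism.

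\begin{lemma}\label{nash}
There is $\alpha>0$ such that for every $\delta\in(0,1/2)$ there is an embedding $F\colon Y\to\R^d$ with the following properties.
\begin{enumerate}
\item[(i)] It is a smooth embedding on each closed cell, it agrees with $F_0$ near the $1$-skeleton, and $F^{-1}(B_q)=Y_q$.
\item[(ii)] On each square the ratio of the singular values of $dF$ is at most $1+\delta$.
\item[(iii)] Let $\sigma(y)$ be the norm of $dF$ at $y$, a positive continuous function on $Y$. Then
\[
|F(y)-F(y')|\ge\alpha\sigma(y)\,d_Y(y,y'),\qquad
\dist(F(y),B_q)\ge\alpha\sigma(y)\,d_Y(y,Y_q)
\]
whenever the distances on the right are small enough, depending on $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the basic step of Nash \cite{Na} and Kuiper \cite{Ku}. Let $f$ be a smooth embedding of a square in $\R^d$, with induced metric $g$. Let $l$ be a linear function and $a$ a smooth function with compact support in the interior. Then there are smooth embeddings, equal to $f$ off the support of $a$, that converge uniformly to $f$ and whose induced metrics converge uniformly to $g+a^2dl^2$. For $d\ge4$ one takes
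\[
f+\frac a\lambda\bigl(\cos(\lambda l)\,\nu_1+\sin(\lambda l)\,\nu_2\bigr),\qquad\lambda\to\infty,
\]
with orthonormal normal fields $\nu_1,\nu_2$. For $d=3$ one uses Kuiper's corrugation, repeated with small amplitudes.

Let $g$ be the metric induced by $F_0$ on a square with coordinates $s,t$. Near the boundary it satisfies (ii) with $\delta/2$. Let $0\le\varphi\le1$ be a smooth function with compact support in the interior, equal to $1$ outside that neighborhood. For a large constant $A$, the form $A(ds^2+dt^2)-g$ is a combination of $ds^2$, $dt^2$, $(ds+dt)^2$ and $(ds-dt)^2$ with smooth positive coefficients. Four steps therefore give embeddings, uniformly close to $F_0$, whose metrics approximate
\[
(1-\varphi^2)\,g+\varphi^2A\,(ds^2+dt^2).
\]
This metric satisfies (ii) with $\delta/2$ everywhere. The part of the square that is moved lies at positive distance from the other cells and from the balls $B_q$. So we obtain (i) and (ii).

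The map $F_0$ is locally bi-Lipschitz, and its image is a radial cone near each $\partial B_q$. So it satisfies (iii) with some $\alpha\le1/2$, which does not depend on $\delta$. This gives (iii) for $F$ near the $1$-skeleton. Elsewhere (iii) follows from (ii) and uniform differentiability.
\end{proof}

\subsection*{Placing the balls}
Fix a tile from Proposition~\ref{tile} with $\eta<\alpha/4$. Next choose $\delta$ small, then $F$ as in Lemma~\ref{nash}, and finally a large integer $M$. Subdivide $Y$ into small squares and edges of side $1/M$. Triangulate each small square by a copy of $T$, and each small edge like a side of $T$. These triangulations agree because the tile is symmetric.

Let $N$ be the result, with a cone attached to each $Y_q$. It is PL homeomorphic to $X$. It is also a flag complex. Indeed, a set of pairwise adjacent vertices that includes an inner vertex of a tile lies in that tile. The subdivided $1$-skeleton is full and has no $3$-cycles, and each $Y_q$ is full in it.

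For a vertex $y\in Y$ of $N$, let $r(y)$ be the radius of the corresponding disc of the tile. The \emph{model ball} at $y$ has center $F(y)$ and radius $\sigma(y)r(y)/M$. Magnify the image of a small cell by $M/\sigma$, with $\sigma$ evaluated at any point of the cell. Its model balls then differ from a congruent copy of the tile, or of a side of the tile, by $O(\delta)+o(1)$ as $M\to\infty$. The estimate is uniform over the cells. We correct the model balls in three stages. At each stage the corrections, on the magnified scale, are as small as we please when $\delta$ is small and $M$ is large.

First keep the model balls at the vertices of the small cells. If such a vertex lies in $Y_q$, push the center radially outwards, by $O(M^{-2})$ before magnification, to make the ball orthogonal to $B_q$.

Next, along each small edge, choose the remaining balls in order. Each must be orthogonal to the preceding one. The last must also be orthogonal to the ball at the far end, and all must be orthogonal to $B_q$ if the edge lies in $Y_q$. In the limiting picture $B_q$ is a half-space whose boundary contains the edge. The discs of the tile satisfy these linear conditions exactly in that picture, and the conditions on each disc, at most three, are independent. So small corrections suffice.

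Finally, fill in each small square by Proposition~\ref{tile}(b). Assign $B_q$ to the apex of the cone on $Y_q$. Now any two adjacent vertices of $N$ have orthogonal balls.

\subsection*{Disjointness}
It remains to show that nonadjacent vertices have disjoint balls. For two vertices in a common small cell this holds because it holds in the tile and the errors are small. We may also assume that the ball at each $y$ lies within distance $2\sigma(y)r(y)/M$ of $F(y)$.

Consider the smallest closed small cell containing $y$. Any point outside the open star of this cell is at distance at least $m(y)/M$ from $y$. In particular this applies to any vertex $y'$ that shares no small cell with $y$, and to all of $Y_q$ if $y\notin Y_q$.

Let $y,y'$ share no small cell, and say $\sigma(y)\ge\sigma(y')$. By Proposition~\ref{tile}(a),
\[
\frac{2\sigma(y)r(y)+2\sigma(y')r(y')}{M}<4\eta\,\sigma(y)\,d_Y(y,y')<\alpha\sigma(y)\,d_Y(y,y').
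\]
If $d_Y(y,y')$ is small enough for Lemma~\ref{nash}(iii), then the last term is at most $|F(y)-F(y')|$, and the balls are disjoint. Otherwise $|F(y)-F(y')|$ is bounded below independently of $M$, and the balls are disjoint because $M$ is large. The same argument, with the second inequality of (iii), shows that the ball at $y$ misses $B_q$ unless $y\in Y_q$. The balls $B_q$ are disjoint from each other by choice.

We have found a pattern with nerve $N$, and Theorem~\ref{main} is proved.

\begin{thebibliography}{99}

\bibitem{BM} M. Bestvina and G. Mess, The boundary of negatively curved groups, \emph{J. Amer. Math. Soc.} \textbf{4} (1991), 469--481.

\bibitem{Bo} M. Bourdon, Sur la dimension de Hausdorff de l'ensemble limite d'une famille de sous-groupes convexes co-compacts, \emph{C. R. Acad. Sci. Paris} \textbf{325} (1997), 1097--1100.

\bibitem{CL} B. Chow and F. Luo, Combinatorial Ricci flows on surfaces, \emph{J. Differential Geom.} \textbf{63} (2003), 97--129.

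\bibitem{Da} M. W. Davis, \emph{The Geometry and Topology of Coxeter Groups}, Princeton University Press, 2008.

\bibitem{DLMR} S. Douba, G.-S. Lee, L. Marquis and L. Ruffoni, Convex cocompact groups with three-dimensional limit sets, arXiv:2604.00466.

\bibitem{Dr} A. N. Dranishnikov, Boundaries of Coxeter groups and simplicial complexes with given links, \emph{J. Pure Appl. Algebra} \textbf{137} (1999), 139--151.

\bibitem{Ka1} M. Kapovich, Conformally flat metrics on 4-manifolds, \emph{J. Differential Geom.} \textbf{66} (2004), 289--301.

\bibitem{Ka2} M. Kapovich, Kleinian groups in higher dimensions, arXiv:math/0701370.

\bibitem{Ku} N. H. Kuiper, On $C^1$-isometric imbeddings I, II, \emph{Indag. Math.} \textbf{17} (1955), 545--556, 683--689.

\bibitem{MYZ} J. Ma, J. Yoon and F. Zheng, Discrete embeddings of hyperbolic groups with Pontryagin-surface boundaries, arXiv:2608.18163.

\bibitem{MZ} J. Ma and F. Zheng, Infinitely many quasi-isometry classes of high-dimensional Kleinian groups with Menger limit sets, arXiv:2612.34152.

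\bibitem{Na} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} \textbf{60} (1954), 383--396.

\bibitem{RS} B. Rodin and D. Sullivan, The convergence of circle packings to the Riemann mapping, \emph{J. Differential Geom.} \textbf{26} (1987), 349--360.

\bibitem{Th} W. P. Thurston, \emph{The Geometry and Topology of Three-Manifolds}, Princeton lecture notes, 1978--81.

\bibitem{Vi} E. B. Vinberg, Hyperbolic reflection groups, \emph{Russian Math. Surveys} \textbf{40} (1985), 31--75.

\end{thebibliography}

\end{document}
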